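\documentclass[letterpaper,11pt]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\O{\mathcal{O}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fc{\mathfrak{c}}
\def\fj{\mathfrak{j}}
\def\fm{\mathfrak{m}}

\begin{document}

\title{The geometric genus of isolated complete intersection singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every isolated complete intersection singularity of dimension
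$n\ge2$ and codimension $r$ satisfies $C_{n,r}\,p_g\le\mu+\mu'$. Here $p_g$ is the
geometric genus, $\mu$ and $\mu'$ are the Milnor numbers of the singularity and of
a hyperplane section, and $C_{n,r}$ is the constant in Kerner and N\'emethi's
corrected form of Durfee's conjecture. The constant is optimal. It follows that the
conjecture holds (1) up to a factor of at most two for all singularities, and
(2) exactly, when the projectivized tangent cone is a complete intersection with
isolated singularities.
\end{abstract}

\maketitle

\section{Introduction}

The Milnor number $\mu$ of an isolated complete intersection singularity measures
the topology of its smoothing, while the geometric genus $p_g$ counts the
holomorphic forms of top degree that acquire poles on a resolution. Durfee
\cite{Dur78} conjectured that $6p_g\le\mu$ in dimension two, and the expected
inequality for hypersurfaces of dimension $n$ is $(n+1)!\,p_g\le\mu$. This has been
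verified for several classes of singularities, among them weighted homogeneous
hypersurfaces \cite{XY93,YZ06}, suspensions of plane curves \cite{Nem98}, and
absolutely isolated surface singularities in $\C^3$ \cite{Mel00}.

Kerner and N\'emethi \cite{KN12,KN13} found that the coefficient $(n+1)!$ is too
large in every codimension $r\ge2$, and proposed the following replacement.

\begin{defi}
For positive integers $n$ and $r$, with $N=n+r$, let
\[
C_{n,r}:=\binom{N-1}{n}\frac{N!}{r!\,S(N,r)},
\]
where $S(N,r)$ is the Stirling number of the second kind.
\end{defi}

For example, $C_{n,1}=(n+1)!$ and $C_{2,r}=12(r+1)/(3r+1)$. The \emph{corrected
Durfee conjecture} predicts that
\begin{equation}\label{eq:conj}
C_{n,r}\,p_g(X)\le\mu(X)
\end{equation}
for every isolated complete intersection singularity $X\subset(\C^{n+r},0)$ of
dimension $n\ge3$. Its authors proved it for cones.

\begin{thm}[\cite{KN13}]\label{t:KN}
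The inequality \eqref{eq:conj} holds if $n\ge3$ and $X$ is the cone over a smooth
complete intersection of $r$ hypersurfaces of degree at least two in $\P^{n+r-1}$.
\end{thm}

For surfaces there are bounds that need no assumption on the shape of the
equations. We refer to the work of Koll\'ar and N\'emethi on the signature
\cite{KoN17}, and especially to that of Enokizono \cite{Eno21}, who showed that
$C_{2,r}\,p_g\le\mu+1-\chi_{\rm top}(A)$, where $A$ is the exceptional curve of the
minimal resolution. These arguments rely on the theory of surfaces.

In this paper we obtain the constant $C_{n,r}$ in every dimension and codimension,
with a Milnor number of lower dimension as the correction term.

\begin{thm}\label{t:main}
Let $X\subset(\C^{n+r},0)$ be an isolated complete intersection singularity of
dimension $n\ge2$. Let $H$ be a germ of smooth hypersurface at $0$ such that
$X\cap H$ is an isolated singularity of dimension $n-1$. Then
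\[
C_{n,r}\,p_g(X)\le\mu(X)+\mu(X\cap H).
\]
\end{thm}

The constant cannot be increased for any $n$ and $r$, and for $n=2$ and $r\ge2$ the
last term cannot be omitted (see Remark~\ref{r:sharp}). For $n\ge3$ the conjecture
says that it can be omitted. \emph{We have not been able to remove this term in
general, so the full conjecture is not proved here.} The theorem does imply it up
to a small factor.

\begin{cor}\label{c:factor}
Let $X$ be as in Theorem~\ref{t:main}, and suppose that its equations vanish to
order at least $\nu\ge2$ at the origin. Then
\[
C_{n,r}\,p_g(X)\le\frac{\nu}{\nu-1}\,\mu(X).
\]
In particular, $C_{n,r}\,p_g(X)\le2\mu(X)$ if $n+r$ is the embedding dimension of $X$.
\end{cor}

The correction term does no harm when the theorem is applied on the blow-up of $X$,
with the exceptional divisor in the role of $H$. This extends Theorem~\ref{t:KN} as
follows.

\begin{cor}\label{c:cone}
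Let $X=(f_1=\dots=f_r=0)$ be as in Theorem~\ref{t:main}. Suppose that the initial
forms of the $f_j$ have degrees $d_j\ge2$ and define a subscheme
$Z\subset\P^{n+r-1}$ of dimension $n-1$ with finitely many singular points. If
$X_0$ is the cone over a smooth complete intersection of multidegree
$(d_1,\dots,d_r)$, then
\[
\mu(X)-C_{n,r}\,p_g(X)\ge\mu(X_0)-C_{n,r}\,p_g(X_0).
\]
In particular, the corrected Durfee conjecture holds for $X$ when $n\ge3$.
\end{cor}

There is no restriction here on the number or the type of the singular points of
$Z$, nor on the terms of higher order in the equations.

The proof of Theorem~\ref{t:main} starts from the fact that $p_g$ is the colength
of the multiplier ideal of $X$. After reduction modulo $p$, the Frobenius power of
this ideal contains a fixed power of the maximal ideal times
$(f_1\cdots f_r)^{p-1}$, and it is closed under differentiation. The leading terms
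along $X$ of the successive derivatives are governed by the powers of the Jacobian
module, and a convexity argument compares the resulting length with the
Buchsbaum--Rim multiplicity. The link between multiplier ideals and Frobenius is due
to Smith \cite{Smi00} and Hara \cite{Har01}, the role of $(f_1\cdots f_r)^{p-1}$
goes back to Fedder \cite{Fed83}, and the study of Frobenius powers through
differential operators follows \cite{ABL05}. Leading terms are used to estimate
multiplicities in the manner of \cite{Mus02,LM09}.

Section~\ref{s:const} interprets $C_{n,r}$ as the best constant in an inequality
for convex functions. The corollaries are deduced in Section~\ref{s:cor}.
Section~\ref{s:prelim} collects the facts on multiplicities and Frobenius powers
that we need, and Theorem~\ref{t:main} is proved in Section~\ref{s:proof}. We always
write $N=n+r$. Smooth germs count as isolated singularities, with $\mu=p_g=0$.

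\section{The constant $C_{n,r}$}\label{s:const}

For $u\in\R^r$ we write $|u|=\sum_j|u_j|$. Let
$\Delta=\{\theta\in\R^r_{>0}\mid|\theta|=1\}$, and let $d\theta$ be the uniform
probability measure on $\Delta$.

\begin{lem}\label{l:integral}
We have
\[
\int_{(0,1)^r}|u|^n\,du=\frac{(N-1)!}{(r-1)!\,C_{n,r}}.
\]
\end{lem}

\begin{proof}
The $r$-th forward difference of $t^N$ at $t=0$ equals $r!\,S(N,r)$. It is also the
integral over the cube of the $r$-th derivative $\frac{N!}{n!}t^n$ evaluated at
$t=|u|$. The integral in the statement is therefore $n!\,r!\,S(N,r)/N!$.
\end{proof}

\begin{prop}\label{p:convex}
Let $v\colon\R^r_{>0}\to\R$ be convex, homogeneous of degree $n$, and bounded on
$\Delta$. Then
\[
C_{n,r}\int_{(0,1)^r}v(u)\,du\le\frac{(N-1)!}{(r-1)!}\int_\Delta v(\theta)\,d\theta.
\]
\end{prop}

\begin{proof}
If $r=1$ then equality holds, so let $r\ge2$. For $0<\rho<r$, the slice $|u|=\rho$
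of the cube is $\rho K$, where
\[
K=\{\theta\in\Delta\mid\theta_j<1/\rho\text{ for all }j\}.
\]
By homogeneity and Lemma~\ref{l:integral}, it suffices to show that the mean of $v$
on $K$ is at most its mean on $\Delta$.

For $i<j$ and a function $\varphi$ on $\Delta$, let $(P_{ij}\varphi)(\theta)$ be the
mean of $\varphi$ on the chord of $\Delta$ through $\theta$ in the direction
$e_i-e_j$. For instance,
\[
(P_{12}\varphi)(\theta)=\int_0^1
\varphi\big(t(\theta_1+\theta_2),(1-t)(\theta_1+\theta_2),\theta_3,\dots,\theta_r\big)\,dt.
\]
For fixed $t$ the argument of $\varphi$ is linear in $\theta$. Hence $P_{ij}$ takes
bounded convex functions to bounded convex functions.

The set $K$ is convex and invariant under permutations of the coordinates, so it
meets each of these chords, if at all, in a segment with the same midpoint. The mean
of a convex function on a segment does not increase when the segment is shrunk about
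its midpoint. By Fubini's theorem,
\[
\int_K\varphi\,d\theta\le\int_KP_{ij}\varphi\,d\theta
\]
for every bounded convex $\varphi$. If $P$ is the arithmetic mean of the operators
$P_{ij}$, we obtain $\int_Kv\,d\theta\le\int_KP^mv\,d\theta$ for all $m\ge1$.

Each $P_{ij}$ is an orthogonal projection of $L^2(\Delta)$. Thus $P$ is self-adjoint
with spectrum in $[0,1]$, and $P^mv$ converges in $L^2$ to the projection of $v$ on
the fixed space of $P$. A function fixed by $P$ is fixed by every $P_{ij}$. Its
distributional derivatives in all the directions $e_i-e_j$ then vanish, so it is
constant. Therefore $P^mv$ converges to the constant $\int_\Delta v\,d\theta$, and
the assertion follows.
\end{proof}

\begin{rmk}\label{r:sharp}
Let $X$ be the cone over a smooth complete intersection of multidegree
$(d,\dots,d)$, and let $H$ be a general hyperplane. As $d\to\infty$, we have
\[
\mu(X)\sim\binom{N-1}{n}d^N,\qquad
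p_g(X)\sim\frac{r!\,S(N,r)}{N!}\,d^N,\qquad
\mu(X\cap H)=O(d^{N-1}).
\]
Hence the constant in Theorem~\ref{t:main} is optimal. If $n=2$, $r\ge2$ and $d$ is
large, then $\mu(X)<C_{2,r}\,p_g(X)$. We refer to \cite{KN12,KN13} for these
computations.
\end{rmk}

\section{Proofs of the corollaries}\label{s:cor}

We first recall the L\^e--Greuel formula \cite{Le74,Gre75}. If
$W=(g_1=\dots=g_{s-1}=0)$ and $W'=W\cap(g_s=0)$ are isolated complete intersection
singularities of codimensions $s-1$ and $s$, then
\begin{equation}\label{eq:LG}
\mu(W)+\mu(W')=\dim_\C\O_{W,0}/\big(s\times s\text{ minors of }
(\partial g_j/\partial x_i)\big).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{c:factor}]
After replacing the equations $f_1,\dots,f_r$ of $X$ with general linear
combinations, we may assume that $W=(f_1=\dots=f_{r-1}=0)$ has an isolated
singularity. Choose general linear coordinates and let $H=(x_1=0)$. Let
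$\Gamma\subset W$ be the subscheme defined by the maximal minors of the
$r\times(N-1)$ matrix $(\partial f_j/\partial x_i)_{i\ge2}$. Applying \eqref{eq:LG}
to $X\cap H\subset X$, and then inside $H$ to $X\cap H\subset W\cap H$, we get
\[
\dim_\C\O_{\Gamma,0}/(f_r)=\mu(X)+\mu(X\cap H),\qquad
\dim_\C\O_{\Gamma,0}/(x_1)=\mu(W\cap H)+\mu(X\cap H).
\]
In particular $\Gamma$ has the expected dimension one, and being determinantal it is
Cohen--Macaulay. The two lengths are therefore the sums of the orders of $f_r$ and
of $x_1$ along the branches of $\Gamma$, counted with their multiplicities.

The curve $\Gamma$ is the relative polar curve of $f_r|_W$ with respect to the
general linear form $x_1$. By Teissier's transversality theorem for polar varieties
\cite[Chapitre~IV]{Tei82}, none of its branches is tangent to $H$. On each branch,
the order of $f_r$ is thus at least $\nu$ times the order of $x_1$. It follows that
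$\mu(X)+\mu(X\cap H)\ge\nu\,\mu(X\cap H)$. Hence
$\mu(X\cap H)\le\mu(X)/(\nu-1)$, and Theorem~\ref{t:main} gives the result.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:cone}]
By finite determinacy we may take the $f_j$ to be polynomials. We work over a Milnor
ball for $X$. Let $B$ be its blow-up at $0$, with exceptional divisor $E$. Each
$f_j$ defines a section of $\O_B(-d_jE)$. These sections cut out the proper transform
$X'$ of $X$, and $X'\cap E=Z$. Let $P_1,\dots,P_s$ be the singular points of $Z$,
and let $X_i$ and $Z_i$ be the germs of $X'$ and $Z$ at $P_i$. The variety $X'$ is
smooth away from the $P_i$. Theorem~\ref{t:main}, with $H=E$, gives
\begin{equation}\label{eq:local}
C_{n,r}\,p_g(X_i)\le\mu(X_i)+\mu(Z_i).
\end{equation}

We compare the genera first. Let $\fm$ be the maximal ideal of $\O_{X,0}$, and let
$k=\max\{0,\sum d_j-N+1\}$. By adjunction, the forms in $\fm^k\omega_X$ extend to
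sections of $\omega_{X'}$. The tangent cone of $X$ has the same Hilbert function as
$X_0$, so $\dim_\C\O_{X,0}/\fm^k=p_g(X_0)$. A section of $\omega_{X'}$ is regular on
a resolution of $X'$ as soon as it satisfies $p_g(X_i)$ linear conditions at each
$P_i$. Therefore
\begin{equation}\label{eq:genus}
p_g(X)\le p_g(X_0)+\sum_ip_g(X_i).
\end{equation}

Next we show that
\begin{equation}\label{eq:milnor}
\mu(X)=\mu(X_0)+\sum_i\big(\mu(X_i)+\mu(Z_i)\big);
\end{equation}
compare \cite{Mel00} for hypersurfaces. Let $g_j$ be general forms of degree $d_j$
with sufficiently small coefficients. Define $X_g$, $X'_g$ and $Z_g$ as above, using
the equations $f_j+g_j$. The forms of degree $d_j$ generate $\O_B(-d_jE)$, so $X'_g$
and $Z_g$ are smooth by Bertini's theorem. The only singular point of $X_g$ is the
origin. It is semi-homogeneous and has Milnor number $\mu(X_0)$ \cite{GH78}. A
Milnor fiber of $X$ is obtained from $X_g$ by smoothing this point. Since links have
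Euler characteristic zero, we find
\[
(-1)^n\big(\mu(X)-\mu(X_0)\big)=\chi(X_g\setminus\{0\})=\chi(X'_g\setminus Z_g).
\]
Fix, before choosing the $g_j$, small balls $B_i$ around the points $P_i$. Outside
these balls the pairs $(X'_g,Z_g)$ and $(X',Z)$ are diffeomorphic, by Ehresmann's
theorem. The spaces $X'\setminus Z$ and $(X'\setminus Z)\cap B_i$ have Euler
characteristic zero, so the part outside the balls contributes nothing. Inside
$B_i$, the varieties $X'_g$ and $Z_g$ are Milnor fibers of $X_i$ and $Z_i$. Thus
\[
\chi(X'_g\setminus Z_g)=\sum_i\big((-1)^n\mu(X_i)-(-1)^{n-1}\mu(Z_i)\big),
\]
which proves \eqref{eq:milnor}.

The first assertion follows from \eqref{eq:local}, \eqref{eq:genus} and
\eqref{eq:milnor}. The second then follows from Theorem~\ref{t:KN}.
\end{proof}

\section{Multiplicities and Frobenius powers}\label{s:prelim}

Let $(R,\fm)$ be the local ring of a closed point on a complex variety of dimension
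$n$. We write $\ell$ for length and $e(\fb)$ for the Hilbert--Samuel multiplicity of
an ideal $\fb$ of finite colength, with $e(\fb)=0$ if $\fb=R$.

\begin{lem}\label{l:shift}
There is a constant $\gamma$, depending only on $R$, such that
\[
\ell(\fb/\fm^j\fb)\le\gamma\,j\,(k+j)^{n-1}
\]
for all $j,k\ge0$ and every ideal $\fb\supset\fm^k$.
\end{lem}

\begin{proof}
Fix a nonzero $x\in\fm$. Multiplication by $x$ on $R/\fm\fb$ has kernel and cokernel
of the same length, and the kernel contains $\fb/\fm\fb$. Hence
\[
\ell(\fb/\fm\fb)\le\ell\big(R/(\fm^{k+1}+xR)\big)\le\gamma\,(k+1)^{n-1},
\]
because $R/xR$ has dimension $n-1$. Apply this to $\fb,\fm\fb,\dots,\fm^{j-1}\fb$.
\end{proof}

A \emph{graded family} indexed by $\N^r$ is a collection of ideals $\fb_a\subset R$
of finite colength such that $\fb_0=R$ and $\fb_a\fb_{a'}\subset\fb_{a+a'}$. For such
a family there is an integer $c$ with $\fb_a\supset\fm^{c|a|}$ for all $a$.

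\begin{thm}[{\cite[Theorem~3.8]{LM09}, \cite{Cut14}}]\label{t:vol}
For every graded family $(\fb_t)_{t\in\N}$, the following two limits exist and are
equal:
\[
\lim_{t\to\infty}\frac{\ell(R/\fb_t)}{t^n}=\lim_{t\to\infty}\frac{e(\fb_t)}{n!\,t^n}.
\]
\end{thm}

The cited results concern proper ideals. If $\fb_t=R$ for some $t>0$, then all the
ideals contain a fixed power of $\fm$, and both limits are zero.

\begin{prop}\label{p:volume}
Let $(\fb_a)_{a\in\N^r}$ be a graded family. There is a convex function
$v\colon\R^r_{>0}\to\R_{\ge0}$, homogeneous of degree $n$ and bounded on $\Delta$,
with the following properties.
\begin{enumerate}
\item For $a\in\Z^r_{>0}$, we have
$\displaystyle v(a)=\lim_{t\to\infty}\frac{e(\fb_{ta})}{n!\,t^n}$.
\item For every integer $j\ge0$, we have
$\displaystyle\lim_{k\to\infty}\frac1{k^N}\sum_{a\in\{0,\dots,k-1\}^r}
\ell(R/\fm^j\fb_a)=\int_{(0,1)^r}v(u)\,du$.
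\item We have $\displaystyle\lim_{k\to\infty}\frac{(r-1)!}{k^{N-1}}\sum_{|a|=k}
\ell(R/\fb_a)=\int_\Delta v(\theta)\,d\theta$.
\end{enumerate}
\end{prop}

We call $v$ the \emph{volume function} of the family.

\begin{proof}
Define $v$ on integral points by (1), and on rational points by homogeneity. The
Minkowski inequality $e(\fb\fb')^{1/n}\le e(\fb)^{1/n}+e(\fb')^{1/n}$ of Teissier
and Rees--Sharp \cite{RS78} shows that $v^{1/n}$ is subadditive, hence convex. It is
also bounded by a multiple of $|a|$. It is therefore locally Lipschitz and extends
to a convex function on $\R^r_{>0}$. Its $n$-th power $v$ is convex as well.

We claim that if $a_k\in\N^r$ and $a_k/k\to u\in\R^r_{>0}$, then
\begin{equation}\label{eq:pointwise}
\ell(R/\fb_{a_k})/k^n\longrightarrow v(u).
\end{equation}
If $a\le a'$ componentwise, then $\fb_{a'}\supset\fm^{c|a'-a|}\fb_a$. By
Lemma~\ref{l:shift},
\begin{equation}\label{eq:lip}
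\ell(R/\fb_{a'})\le\ell(R/\fb_a)+\gamma c^n\,|a'-a|\,|a'|^{n-1}.
\end{equation}
Choose rational points $u^\pm\in\R^r_{>0}$ with $u^-<u<u^+$ componentwise, and let
$q$ be a common denominator. With $k'=q\lfloor k/q\rfloor$, we have
$k'u^-\le a_k\le k'u^+$ for large $k$. By \eqref{eq:lip} and Theorem~\ref{t:vol},
every limit point of the sequence in \eqref{eq:pointwise} lies between
$v(u^+)-\varepsilon$ and $v(u^-)+\varepsilon$, where
$\varepsilon=\gamma c^n|u^+-u^-|\,|u^+|^{n-1}$. Letting $u^\pm$ tend to $u$ proves
the claim.

In the sums of (2) and (3) we have $|a|\le rk$. The numbers $\ell(R/\fb_a)/k^n$ are
thus uniformly bounded, and by Lemma~\ref{l:shift} the factor $\fm^j$ changes them by
$O(1/k)$. Both statements now follow from \eqref{eq:pointwise} by dominated
convergence.
\end{proof}

We identify $R^r$ with the module of linear forms in $R[y]=R[y_1,\dots,y_r]$. For a
submodule $M\subset R^r$, we denote by $M^k\subset R[y]_k$ the submodule generated by
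the products of $k$ elements of $M$.

\begin{thm}[\cite{BR64}]\label{t:BR}
Suppose that $R$ is Cohen--Macaulay, and that $M\subsetneq R^r$ has finite colength
and is generated by the columns of an $r\times(N-1)$ matrix. Let $e(M)$ be the
colength of the ideal of maximal minors of this matrix. Then
\[
\ell(R[y]_k/M^k)=e(M)\frac{k^{N-1}}{(N-1)!}+O(k^{N-2}).
\]
\end{thm}

In the rest of this section we work over a perfect field $\kappa$ of characteristic
$p>0$. Let $\O$ be the local ring of $\kappa[x_1,\dots,x_N]$ at the origin. It is
free over $\O^p$, with basis the monomials $x^b$ for $b\in\{0,\dots,p-1\}^N$. The
\emph{Frobenius power} $\fa^{[p]}$ of an ideal $\fa\subset\O$ is the ideal generated
by the $p$-th powers of its elements. It is stable under the partial derivatives
$\partial_i=\partial/\partial x_i$, and if $\fa$ has finite colength then
\begin{equation}\label{eq:frob}
\ell(\O/\fa^{[p]})=p^N\ell(\O/\fa).
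\end{equation}

Let $I=(f_1,\dots,f_r)\subset\O$ be generated by a regular sequence, suppose that
$\bar R=\O/I$ is normal, and put $F=f_1\cdots f_r$. The next lemma is the easy
direction of the comparison between multiplier ideals and test ideals
\cite{Smi00,Har01}, written in the form of Fedder's criterion \cite{Fed83}.

\begin{lem}\label{l:cartier}
Let $Y\to\operatorname{Spec}\bar R$ be a resolution of singularities, and let
$\Omega$ generate $\omega_{\bar R}$. Let $\fa\subset\O$ be the ideal of those $g$ for
which $g\Omega$ is regular on $Y$. Then $F^{p-1}\fa\subset\fa^{[p]}$.
\end{lem}

\begin{proof}
For $g\in\O$ write $gF^{p-1}=\sum_b\varphi_b(g)^px^b$. Each $\varphi_b$ is additive
and satisfies $\varphi_b(h^pg)=h\varphi_b(g)$. Since $F^{p-1}I\subset I^{[p]}$, it
preserves $I$ and induces a map on $\bar R$. By duality for the Frobenius morphism of
the Gorenstein ring $\bar R$, there is $u_b\in\bar R$ such that
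\[
\varphi_b(g)\,\Omega=\mathcal C(u_bg\,\Omega)\quad\text{for all }g,
\]
where $\mathcal C$ is the Cartier operator on rational forms of top degree. This
operator preserves the forms that are regular on $Y$. Hence
$\varphi_b(\fa)\subset\fa$ for all $b$, which is the assertion.
\end{proof}

The following estimate is the main step in the proof of Theorem~\ref{t:main}. Let
\[
L_i=\sum_{j=1}^r(\partial_if_j)\,y_j\in\bar R[y]_1\qquad(1\le i\le N),
\]
let $\bar M\subset\bar R^r$ be generated by any subset of the $L_i$, and let
$\bar\fm$ be the maximal ideal of $\bar R$.

\begin{prop}\label{p:frob}
Let $\fa\subset\O$ be an ideal that contains $I$ and $(x_1,\dots,x_N)^j$ and
satisfies $F^{p-1}\fa\subset\fa^{[p]}$. Then
\[
p^N\ell(\O/\fa)\le
\ell\Big(\bar R[y]\Big/\Big((y_1^p,\dots,y_r^p)+\bigoplus_{k\ge0}\bar\fm^j\bar M^k\Big)\Big),
\]
where the quotient on the right is one of $\bar R$-modules.
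\end{prop}

\begin{proof}
Let $G$ be the associated graded ring of $\O/\fa^{[p]}$ for the $I$-adic filtration.
By \eqref{eq:frob}, its length is $p^N\ell(\O/\fa)$. Since $f_s^p\in\fa^{[p]}$ for
all $s$, there is a surjection
\[
\psi\colon\bar R[z_1,\dots,z_r]/(z_1^p,\dots,z_r^p)\longrightarrow G
\]
which sends $z_s$ to the class of $f_s$ in degree one.

Let $w=(z_1\cdots z_r)^{p-1}$. A polynomial $Q\in\bar R[y]$ acts on $w$ as the
differential operator $Q(\partial_z)$ obtained by replacing $y_s$ with
$\partial/\partial z_s$. A monomial $y^a$ sends $w$ to a nonzero scalar multiple of
$w/z^a$ if all $a_s\le p-1$, and to zero otherwise. Therefore
$Q\mapsto Q(\partial_z)w$ is an isomorphism of $\bar R$-modules
\[
\iota\colon\bar R[y]/(y_1^p,\dots,y_r^p)\longrightarrow\bar R[z]/(z_1^p,\dots,z_r^p).
\]
It suffices to show that $\psi\circ\iota$ vanishes on $\bar\fm^j\bar M^k$ for
$0\le k\le r(p-1)$.

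If $h\in\O[z]$ is homogeneous of degree $m\ge1$, then the chain rule gives
\[
\partial_i\big(h(f_1,\dots,f_r)\big)\equiv
\big(L_i(\partial_z)h\big)(f_1,\dots,f_r)\pmod{I^m}.
\]
Here $L_i$ is lifted to $\O[y]$ by the formula that defines it. Moreover
$\partial_i(I^{m+1})\subset I^m$. By induction on $k$, we obtain for every $g\in\O$
\[
\partial_{i_1}\cdots\partial_{i_k}(gF^{p-1})\equiv
g\cdot\big((L_{i_1}\cdots L_{i_k})(\partial_z)w\big)(f_1,\dots,f_r)
\pmod{I^{r(p-1)-k+1}}.
\]
If $g\in(x_1,\dots,x_N)^j$, then $gF^{p-1}$ lies in $\fa^{[p]}$, and so does the
left-hand side. The class of the right-hand side in $G_{r(p-1)-k}$ is therefore
zero. This class is $\psi\iota(gL_{i_1}\cdots L_{i_k})$.
\end{proof}

To pass between the two characteristics we use the following case of the generic
freeness lemma of Hochster and Roberts.

\begin{lem}[{\cite[Lemma~8.1]{HR74}}]\label{l:HR}
Let $A$ be a Noetherian domain, let $T\subset T'$ be finitely generated
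$A$-algebras, and let $D\subset T'$ be a finitely generated $T$-submodule. Then
$T'/D$ becomes a free module after one nonzero element of $A$ is inverted.
\end{lem}

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

We may assume that $X$ is singular. Choose coordinates in which $H=(x_1=0)$. Both
$X$ and $X\cap H$ are finitely determined, so we can replace the equations
$f_1,\dots,f_r$ of $X$ with Taylor polynomials of high order without changing the
invariants in the statement. From now on $X$ is an affine neighborhood of the origin
in the zero scheme of these polynomials. We take it irreducible and smooth away from
$0$, with coordinate ring
\[
S=\C[x_1,\dots,x_N]_h/(f_1,\dots,f_r),\qquad h(0)=1.
\]
Let $(R,\fm)$ be its local ring at $0$. It is Gorenstein, and it is normal because
$n\ge2$.

Let $\pi\colon Y\to X$ be a resolution which is an isomorphism away from $0$, and
let $\Omega$ be the generator of $\omega_X$ given by the Poincar\'e residue. The
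multiplier ideal $\fj$ of $X$ is defined by $\pi_*\omega_Y=\fj\,\Omega$. By the
formula of Laufer and Yau \cite{Lau72,Yau77},
\begin{equation}\label{eq:pg}
p_g(X)=\ell(R/\fj).
\end{equation}
Fix an integer $j$ with $\fm^j\subset\fj$.

Let $M\subset R^r$ be generated by the $N-1$ linear forms
$L_i=\sum_s(\partial_if_s)y_s$ with $2\le i\le N$. The L\^e--Greuel formula
\eqref{eq:LG}, applied to $X\cap H\subset X$, shows that $M$ has finite colength and
that
\begin{equation}\label{eq:eM}
e(M)=\mu(X)+\mu(X\cap H).
\end{equation}

Order the monomials in $y$ of each degree lexicographically. For $a\in\N^r$, let
$\fb_a\subset R$ be the ideal of all $g$ such that $M^{|a|}$ contains an element of
the form
\[
g\,y^a+(\text{terms with smaller monomials}).
\]
The order is compatible with multiplication, so $\fb_a\fb_{a'}\subset\fb_{a+a'}$.
Filtering $R[y]_k$ by the monomials, we find
\begin{equation}\label{eq:sum}
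\sum_{|a|=k}\ell(R/\fb_a)=\ell(R[y]_k/M^k).
\end{equation}
In particular $(\fb_a)$ is a graded family. Let $v$ be its volume function.
Theorem~\ref{t:main} will follow from the next bound.

\begin{thm}\label{t:bound}
With the above notation, $\displaystyle p_g(X)\le\int_{(0,1)^r}v(u)\,du$.
\end{thm}

\begin{proof}
The family $(\fb_a)$ need not be finitely generated, so we approximate it before
reducing modulo $p$. Fix an integer $t\ge1$. Let
\[
\bigoplus_{a\in\N^r}\fc_a\,y^a\subset R[y]
\]
be the $R$-subalgebra generated by the modules $\fb_ay^a$ with $|a|\le t$. Then
$(\fc_a)$ is a graded family with $\fc_a\subset\fb_a$. We denote its volume function
by $v_t$.

\begin{lem}\label{l:primes}
For infinitely many primes $p$ we have
\[
p^Np_g(X)\le\sum_{a\in\{0,\dots,p-1\}^r}\ell(R/\fm^j\fc_a).
\]
\end{lem}

\begin{proof}
After shrinking $X$, we may assume that $L_2,\dots,L_N$ generate $S^r$ away from the
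origin. We use the same symbols for submodules of finite colength over $R$ and for
their inverse images over $S$. Choose finitely many elements
\[
Q_\lambda=g_\lambda y^{a_\lambda}+(\text{terms with smaller monomials})
\in M^{|a_\lambda|},\qquad 1\le|a_\lambda|\le t,
\]
such that, for each $a$ with $1\le|a|\le t$, the $g_\lambda$ with $a_\lambda=a$
generate $\fb_a\subset S$. We arrange that these generators include all monomials in
$x$ of some fixed degree.

Let $A\subset\C$ be a finitely generated $\Z$-subalgebra over which all of the
following are defined: the ring $S$, the resolution $\pi$, the ideal $\fj$ with the
inclusion $\fm^j\subset\fj$, and the $Q_\lambda$ with their expressions as forms in
the $L_i$. We indicate the models over $A$ by a subscript. By generic smoothness,
generic flatness and base change, we can invert an element of $A$ so that the
following holds at every closed point of $\operatorname{Spec}A$, with residue field
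$\kappa$.
\begin{enumerate}
\item[(a)] The fiber $X_\kappa$ is a complete intersection of dimension $n$, smooth
away from the origin, and $\pi_\kappa$ is a resolution. We have
$\pi_{\kappa*}\omega_{Y_\kappa}=\fj_\kappa\Omega$, and $\fj_\kappa$ has colength
$p_g(X)$, by \eqref{eq:pg}.
\end{enumerate}

Let $T\subset S_A[y]$ be the $S_A$-subalgebra generated by the terms
$g_\lambda y^{a_\lambda}$, and write $T=\bigoplus_a\fc_{a,A}\,y^a$. By
Lemma~\ref{l:HR}, after inverting one more element of $A$, the module
\[
S_A[y]/\fm_A^jT=\bigoplus_a\big(S_A/\fm_A^j\fc_{a,A}\big)\,y^a
\]
is free over $A$. Each summand is then a finite projective $A$-module. Write
$(\bar R,\bar\fm)$ for the local ring of $X_\kappa$ at the origin and $\bar\fc_a$ for
the ideal of $\bar R$ generated by $\fc_{a,A}$. We conclude:
\begin{enumerate}
\item[(b)] For all $a\in\N^r$ simultaneously,
$\ell(\bar R/\bar\fm^j\bar\fc_a)=\ell(R/\fm^j\fc_a)$.
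\end{enumerate}

The fields $\kappa$ are finite, and infinitely many characteristics occur among
them. Fix one, of characteristic $p$, and let $\bar M$ be generated by the reductions
of $L_2,\dots,L_N$. By (a) and Lemma~\ref{l:cartier}, Proposition~\ref{p:frob}
applies to the inverse image of $\fj_\kappa$ in $\O$. It gives
\[
p^Np_g(X)\le\ell(\bar R[y]/U),\qquad
U=(y_1^p,\dots,y_r^p)+\bigoplus_{k\ge0}\bar\fm^j\bar M^k.
\]

We estimate this length by filtering each $\bar R[y]_k$ by the monomials, as in
\eqref{eq:sum}. If some $a_s\ge p$, then $y^a\in U$, and $y^a$ contributes nothing.
For any $a$, a product $Q_{\lambda_1}\cdots Q_{\lambda_m}$ with
$\sum a_{\lambda_i}=a$ reduces to an element of $\bar M^{|a|}$ of the form
\[
g_{\lambda_1}\cdots g_{\lambda_m}\,y^a+(\text{terms with smaller monomials}).
\]
The coefficients obtained in this way generate $\bar\fc_a$. So the ideal of leading
coefficients of $U$ at $y^a$ contains $\bar\fm^j\bar\fc_a$, and therefore
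\[
\ell(\bar R[y]/U)\le\sum_{a\in\{0,\dots,p-1\}^r}\ell(\bar R/\bar\fm^j\bar\fc_a).
\]
The lemma follows from (b).
\end{proof}

Divide the inequality of Lemma~\ref{l:primes} by $p^N$ and let $p\to\infty$. By
Proposition~\ref{p:volume}(2),
\begin{equation}\label{eq:vt}
p_g(X)\le\int_{(0,1)^r}v_t(u)\,du\qquad\text{for every }t\ge1.
\end{equation}

\begin{lem}\label{l:limit}
As $t\to\infty$, the functions $v_t$ decrease pointwise to $v$.
\end{lem}

\begin{proof}
The ideals $\fc_a$ increase with $t$ and are contained in $\fb_a$. Thus the $v_t$
decrease to a convex function $v_\infty\ge v$. Let $a\in\Z^r_{>0}$ and $m\ge1$. If
$t\ge m|a|$, then $\fc_{kma}\supset(\fb_{ma})^k$ for all $k$, and hence
\[
v_\infty(a)\le v_t(a)\le\frac{e(\fb_{ma})}{n!\,m^n}.
\]
Letting $m\to\infty$ gives $v_\infty(a)\le v(a)$. By homogeneity, $v_\infty$ and $v$
agree at all rational points. Both are convex, hence continuous, so they are equal.
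\end{proof}

Since $v_1$ is bounded on the cube, Theorem~\ref{t:bound} follows from \eqref{eq:vt}
and Lemma~\ref{l:limit} by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Proposition~\ref{p:volume}(3), equation \eqref{eq:sum} and Theorem~\ref{t:BR},
\[
\int_\Delta v(\theta)\,d\theta
=\lim_{k\to\infty}\frac{(r-1)!}{k^{N-1}}\,\ell(R[y]_k/M^k)
=\frac{(r-1)!}{(N-1)!}\,e(M).
\]
Theorem~\ref{t:bound} and Proposition~\ref{p:convex} now give
\[
C_{n,r}\,p_g(X)\le C_{n,r}\int_{(0,1)^r}v(u)\,du
\le\frac{(N-1)!}{(r-1)!}\int_\Delta v(\theta)\,d\theta=e(M).
\]
By \eqref{eq:eM}, the right-hand side is $\mu(X)+\mu(X\cap H)$.
\end{proof}

\begin{thebibliography}{KoN17}

\bibitem[ABL05]{ABL05}
J.~\`Alvarez Montaner, M.~Blickle and G.~Lyubeznik, \emph{Generators of $D$-modules
in positive characteristic}, Math. Res. Lett. \textbf{12} (2005).

\bibitem[BR64]{BR64}
D.~A. Buchsbaum and D.~S. Rim, \emph{A generalized Koszul complex. II. Depth and
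multiplicity}, Trans. Amer. Math. Soc. \textbf{111} (1964).

\bibitem[Cut14]{Cut14}
S.~D. Cutkosky, \emph{Asymptotic multiplicities of graded families of ideals and
linear series}, Adv. Math. \textbf{264} (2014).

\bibitem[Dur78]{Dur78}
A.~H. Durfee, \emph{The signature of smoothings of complex surface singularities},
Math. Ann. \textbf{232} (1978).

\bibitem[Eno21]{Eno21}
M.~Enokizono, \emph{Durfee-type inequality for complete intersection surface
singularities}, Duke Math. J. \textbf{170} (2021).

\bibitem[Fed83]{Fed83}
R.~Fedder, \emph{$F$-purity and rational singularity}, Trans. Amer. Math. Soc.
\textbf{278} (1983).

\bibitem[Gre75]{Gre75}
G.-M. Greuel, \emph{Der Gau\ss-Manin-Zusammenhang isolierter Singularit\"aten von
vollst\"andigen Durchschnitten}, Math. Ann. \textbf{214} (1975).

\bibitem[GH78]{GH78}
G.-M. Greuel and H.~A. Hamm, \emph{Invarianten quasihomogener vollst\"andiger
Durchschnitte}, Invent. Math. \textbf{49} (1978).

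\bibitem[Har01]{Har01}
N.~Hara, \emph{Geometric interpretation of tight closure and test ideals}, Trans.
Amer. Math. Soc. \textbf{353} (2001).

\bibitem[HR74]{HR74}
M.~Hochster and J.~L. Roberts, \emph{Rings of invariants of reductive groups acting
on regular rings are Cohen--Macaulay}, Adv. Math. \textbf{13} (1974).

\bibitem[KN12]{KN12}
D.~Kerner and A.~N\'emethi, \emph{A counterexample to Durfee's conjecture}, C. R.
Math. Acad. Sci. Soc. R. Can. \textbf{34} (2012).

\bibitem[KN13]{KN13}
D.~Kerner and A.~N\'emethi, \emph{The `corrected Durfee's inequality' for
homogeneous complete intersections}, Math. Z. \textbf{274} (2013).

\bibitem[KoN17]{KoN17}
J.~Koll\'ar and A.~N\'emethi, \emph{Durfee's conjecture on the signature of
smoothings of surface singularities}, with an appendix by T.~de Fernex, Ann. Sci.
\'Ec. Norm. Sup\'er. (4) \textbf{50} (2017).

\bibitem[Lau72]{Lau72}
H.~B. Laufer, \emph{On rational singularities}, Amer. J. Math. \textbf{94} (1972).

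\bibitem[LM09]{LM09}
R.~Lazarsfeld and M.~Musta\c t\u a, \emph{Convex bodies associated to linear
series}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{42} (2009).

\bibitem[L\^e74]{Le74}
L\^e D\~ung Tr\'ang, \emph{Calculation of Milnor number of isolated singularity of
complete intersection}, Funct. Anal. Appl. \textbf{8} (1974).

\bibitem[Mel00]{Mel00}
A.~Melle-Hern\'andez, \emph{Milnor numbers for surface singularities}, Israel J.
Math. \textbf{115} (2000).

\bibitem[Mus02]{Mus02}
M.~Musta\c t\u a, \emph{On multiplicities of graded sequences of ideals}, J. Algebra
\textbf{256} (2002).

\bibitem[N\'em98]{Nem98}
A.~N\'emethi, \emph{Dedekind sums and the signature of $f(x,y)+z^N$}, Selecta Math.
(N.S.) \textbf{4} (1998); part II, ibid. \textbf{5} (1999).

\bibitem[RS78]{RS78}
D.~Rees and R.~Y. Sharp, \emph{On a theorem of B.~Teissier on multiplicities of
ideals in local rings}, J. London Math. Soc. (2) \textbf{18} (1978).

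\bibitem[Smi00]{Smi00}
K.~E. Smith, \emph{The multiplier ideal is a universal test ideal}, Comm. Algebra
\textbf{28} (2000).

\bibitem[Tei82]{Tei82}
B.~Teissier, \emph{Vari\'et\'es polaires. II. Multiplicit\'es polaires, sections
planes, et conditions de Whitney}, Algebraic geometry (La R\'abida, 1981), Lecture
Notes in Math., vol.~961, Springer, 1982.

\bibitem[XY93]{XY93}
Y.-J. Xu and S.~S.-T. Yau, \emph{Durfee conjecture and coordinate free
characterization of homogeneous singularities}, J. Differential Geom. \textbf{37}
(1993).

\bibitem[Yau77]{Yau77}
S.~S.-T. Yau, \emph{Two theorems on higher dimensional singularities}, Math. Ann.
\textbf{231} (1977).

\bibitem[YZ06]{YZ06}
S.~S.-T. Yau and L.~Zhang, \emph{An upper estimate of integral points in real
simplices with an application to singularity theory}, Math. Res. Lett. \textbf{13}
(2006).

\end{thebibliography}

\end{document}
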